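\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.65cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\e}{\mathrm e}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\bu}{\mathbf u}
\newcommand{\bU}{\mathbf U}
\newcommand{\bS}{\mathbf S}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Continuous families of solutions to competitive critical systems]{Exact bubble trees and continuous families of solutions\\ to competitive critical systems}
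\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an exact superposition principle for the critical system
\[
-\Delta u_i=\sum_{j=1}^m\beta_{ij}\,u_i^{\frac2{n-2}}u_j^{\frac n{n-2}},\quad u_i\gneqq0\quad\text{in }\RR^n,\quad n\ge5 .
\]
It holds for equal self-interactions and weak competition, and for competition of any strength when the self-interactions are sufficiently unequal. Every finite geodesic tree in hyperbolic $(n+1)$-space with prescribed edge lengths, and with angles that are not too small, yields a finite energy solution. No symmetry and no balancing condition is required. Consequently, for a fixed coupling matrix, the set of solutions modulo the conformal group contains manifolds of arbitrarily large dimension. Moreover, every nonempty compact set is a blow-up set in the weak competition limit, and there are entire solutions with arbitrarily fast growth. The superposition principle extends to every dimension $n\ge3$ for critical couplings that are sublinear in one component.
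\end{abstract}

\maketitle

\section{Introduction}

Fix integers $n\ge3$ and $m\ge2$, and put $q:=\frac n{n-2}$ and $p:=2q-1$. This paper deals with the \emph{critical} system
\begin{equation}\label{E.system}
-\Delta u_i=\sum_{j=1}^m\beta_{ij}\,u_i^{q-1}u_j^{q},\quad u_i\gneqq0\quad\text{in }\RR^n,\quad i\in\{1,\dots,m\},
\end{equation}
the conformally invariant version of the stationary Gross--Pitaevskii equations for a mixture of $m$ species. The self-interactions $\beta_{ii}$ are positive, and two species compete when $\beta_{ij}<0$. The energy of $\bu=(u_1,\dots,u_m)$ is $\|\bu\|^2:=\sum_i\int_{\RR^n}|\nabla u_i|^2dx$.

By the theorem of Caffarelli, Gidas and Spruck \cite{CGS}, the positive solutions of the single equation $-\Delta u=u^p$ are the bubbles
\[
U_{\delta,\xi}(x):=[n(n-2)]^{\frac{n-2}4}\Big(\frac{\delta}{\delta^2+|x-\xi|^2}\Big)^{\frac{n-2}2},\qquad U:=U_{1,0}.
\]
We regard $P=(\delta,\xi)$ as a point of the hyperbolic space $\HH=(0,\infty)\times\RR^n$, whose boundary is $\Sn=\RR^n\cup\{\infty\}$. A conformal map $g$ of $\Sn$ extends to an isometry of $\HH$. It acts on functions by $g\cdot u:=|\det Dg^{-1}|^{1/(2q)}\,u\circ g^{-1}$, and $g\cdot U_P=U_{gP}$. This action preserves \eqref{E.system} and the energy. A solution is \emph{synchronized} if all its components are multiples of one bubble. The basic problem is to understand the set of all other solutions, modulo conformal maps.

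Take first $m=2$, $\beta_{11}=\beta_{22}=1$ and $\beta_{12}=\beta_{21}=\beta$. For $\beta>0$, positive solutions are synchronized (Guo and Liu \cite{GL}). For $\beta<0$, Clapp and Pistoia \cite{CP} found other solutions by a variational argument based on Ding's symmetries \cite{D}, and Gladiali, Grossi and Troestler \cite{GGT} studied bifurcation from the synchronized branch. A third line of work imitates the sign-changing crowns of del Pino, Musso, Pacard and Pistoia \cite{dPMPP}: one component is close to $U$, and the other concentrates at the vertices of a regular $k$-gon. This was proposed by Guo, Li and Wei \cite{GLW} for $n=3$. Fern\'andez, Medina and Pistoia \cite{FMP} pointed out a gap in that argument, and obtained such solutions for fixed $k$ as $\beta\to-\infty$. They exist as $\beta\to0^-$ when $n=4$ (Chen, Medina and Pistoia \cite{ChMP}) and, as predicted in \cite{FMP}, when $n\ge5$ (Ceresa Dussel, Medina and Pistoia \cite{CMP}). Gao, Guo and Zhang \cite{GGZ} treated $n\ge5$, fixed $\beta<0$ and large $k$. For $n\ge5$ the power $q-1$ is less than one, so a component may vanish on an open set. Such \emph{dead cores} were found in \cite{GGZ,GZ,TVY}.

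For $m\ge3$, symmetric solutions were obtained variationally by Clapp, Salda\~na and Szulkin \cite{CSS}. The polygonal solutions of \cite{ChMP,FMP} also exist for $m\ge3$, provided the matrix $(\beta_{ij})$ allows the concentrating components to be rotated copies of one another. It is asked in \cite{CMP} whether such configurations exist for $n\ge5$, and whether the symmetry among the components can be broken.

All these solutions are found inside a symmetry class, and when they concentrate, a balancing condition fixes the bubbles. One might therefore expect solutions to be isolated modulo conformal maps, apart from exceptional couplings such as $\beta=0$. For sign-changing solutions of the single equation, the corresponding nondegeneracy property is a hypothesis in the work of Duyckaerts, Kenig and Merle \cite{DKM}, and it was verified for crowns by Musso and Wei \cite{MW}. We show that competitive systems behave quite differently: their solutions come in continuous families of unbounded dimension.

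Suppose we are given a length $d_j>0$ and an angle $\rho_j\in(0,\pi/8)$ for each \emph{colour} $j\in\{2,\dots,m\}$. An \emph{admissible tree} is a finite tree with coloured edges, drawn in $\HH$ so that
\begin{itemize}
\item each edge of colour $j$ is a geodesic segment of length $d_j$;
\item two edges of colours $j,j'$ with a common vertex form an angle larger than $\rho_j+\rho_{j'}$.
\end{itemize}
Write $\bU_P:=(U_P,0,\dots,0)$. Our main result reads as follows.

\begin{theorem}\label{T.main}
Let $n\ge5$. There are $\beta_\star<0$ and a function $\mu_\star:(-\infty,0)\to(0,\infty)$, depending only on $n$, with the following property. Assume that $\beta_{11}=1$ and that, for each $j\in\{2,\dots,m\}$, we have $\beta_{1j}=\beta_{j1}<0$ and
\begin{equation}\label{E.H}
\text{either}\quad\beta_{jj}=1\ \text{ and }\ \beta_{1j}\ge\beta_\star,\qquad\text{or}\quad\beta_{jj}\ge\mu_\star(\beta_{1j}).
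\end{equation}
The remaining $\beta_{ij}$ are arbitrary real numbers. Then there are $d_j>0$, $\rho_j\in(0,\pi/8)$ and $\mathcal E_j>0$ such that:
\begin{itemize}
\item[(i)] Every admissible tree $\cT$ with $k_j\ge1$ edges of colour $j$, $j=2,\dots,m$, determines a classical solution $\bu_\cT$ of \eqref{E.system}, with
\[
\|\bu_\cT\|^2=\|U\|^2+\sum_{j=2}^mk_j\mathcal E_j .
\]
For each vertex $P$ of $\cT$, one has $\bu_\cT=\bU_P$ on a nonempty open set. The map $\cT\mapsto\bu_\cT$ is injective and continuous in the energy norm, and $g\cdot\bu_\cT=\bu_{g\cT}$ for every conformal map $g$.
\item[(ii)] For every integer $k\ge\max\{n+1,m-1\}$, system \eqref{E.system} has a continuous family of solutions of the same finite energy, parametrized by a manifold of dimension
\[
kn-\tfrac12n(n+1).
\]
No two of them are conformally equivalent, and none is invariant under a conformal map other than the identity.
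\end{itemize}
\end{theorem}

The coupling matrix is fixed in Theorem \ref{T.main}; the thresholds depend neither on $m$ nor on the size of the tree. The second alternative in \eqref{E.H} shows that these families occur for an open set of symmetric matrices, since $\beta_{11}=1$ is only a normalization. The solutions are given by the finite sum \eqref{E.formula} below, with no remainder term.

In the regime $\beta\to0^-$ it follows that nothing restricts the location of blow-up.

\begin{theorem}\label{T.blowup}
Let $n\ge5$, $\beta_{ii}=1$ for all $i$, and $\beta_{1j}=\beta_{j1}=\beta$ for $j\ge2$, the other $\beta_{ij}$ being arbitrary. Let $Z_2,\dots,Z_m\subset\RR^n$ be any nonempty compact sets. For $\beta<0$ close to $0$, there are finite energy solutions $\bu_\beta$ of \eqref{E.system} such that:
\begin{itemize}
\item[(i)] $\sup_Bu_{j,\beta}\to\infty$ as $\beta\to0^-$, for every $j\ge2$ and every open ball $B$ meeting $Z_j$;
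\item[(ii)] given neighbourhoods $O_j$ of $Z_j$, if $|\beta|$ is small then $u_{j,\beta}=0$ outside $O_j$ for $j\ge2$, and $u_{1,\beta}=U$ outside $\bigcup_jO_j$.
\end{itemize}
\end{theorem}

In particular, as far as the concentration points are concerned, both questions from \cite{CMP} have an affirmative answer. The local profile is different from the one there: at each point we use a tower of bubbles rather than a single bubble.

Infinite trees give solutions of infinite energy.

\begin{theorem}\label{T.growth}
Under the assumptions of Theorem \ref{T.main}, for every continuous $\varphi:(0,\infty)\to(0,\infty)$ there are a classical solution of \eqref{E.system} in $\RR^n$ and points $x_l\to\infty$ such that
\[
u_1(x_l)\ge\varphi(|x_l|)\qquad\text{and}\qquad u_1(-x_l)\le C|x_l|^{-\frac{n-2}2}.
\]
\end{theorem}

After a Kelvin transform, these solutions have an isolated singularity which blows up arbitrarily fast along a sequence and is not asymptotically radial. So the upper bound and the asymptotic symmetry proved in \cite{CGS} for the single equation both fail under arbitrarily weak competition.

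The dimension matters only because it makes the coupling sublinear. To see this, consider the system with general critical exponents studied in \cite{CP},
\begin{equation}\label{E.general}
\left\{\begin{aligned}
-\Delta u&=u^p+\beta\tfrac\alpha q\,u^{\alpha-1}v^\gamma&&\text{in }\RR^n,\\
-\Delta v&=\mu v^p+\beta\tfrac\gamma q\,u^\alpha v^{\gamma-1}&&\text{in }\RR^n,
\end{aligned}\right.\qquad \alpha,\gamma>1,\quad\alpha+\gamma=2q .
\end{equation}
For $\alpha=\gamma=q$ this is \eqref{E.system} with $m=2$.

\begin{theorem}\label{T.general}
Let $n\ge3$, $\gamma<2$ and $\beta<0$. For all sufficiently large $\mu$, the conclusions of Theorems \ref{T.main} and \ref{T.growth}, with $m=2$, hold for \eqref{E.general}.
\end{theorem}

If $\alpha,\gamma\ge2$, the strong maximum principle excludes dead cores, so our construction does not apply. This is the case of \eqref{E.system} for $n=3,4$, where we do not know whether continuous families exist for competitive couplings. Nor do we know whether $\beta_\star$ can be taken arbitrarily close to $-1$; see Remark \ref{R.limit}.

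\subsection{Strategy of the proof}
We do not use a Ljapunov--Schmidt reduction. The starting point is the following observation. In a radial solution $(u,v)$, the Pohozaev identity forces $u$ to be exactly a bubble wherever $v$ has a dead core. Thus a radial solution with $v$ supported in an annulus, which we call a \emph{shell}, equals one bubble outside the annulus and another bubble inside it. It is a compactly supported perturbation of $(U,0)$.

Now $U$ is invariant under the rotations of $\Sn$, and the shell is not. If the support of the perturbation is a small spherical cap, we can rotate several copies into disjoint caps and add them. The sum is an exact solution. The same can be done on each inner bubble, and so on, which produces the trees. The idea is analogous to the ``Swiss cheese'' model of Einstein and Straus \cite{ES} in general relativity. It is also related to the superposition of compactly supported solutions of scalar non-Lipschitz equations (see e.g.\ \cite{CEF}), where the background is zero.

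The work lies in finding shells with small caps. We use a shooting argument whose parameter is the position of the free boundary of $v$. For large $\mu$, a shell with a single bump of $v$ exists. For $\mu=1$ and $\beta\to0^-$, we follow the trajectory through an alternating tower of bubbles, whose number tends to infinity. (Alternating towers of fixed height were built in punctured domains of $\RR^4$ in \cite{PST}.) The gaps in the tower are measured in the scale of \cite{CMP,FMP}, and to leading order they obey
\begin{equation}\label{E.recursion}
x_{j+1}+x_{j-1}=x_j^{\frac2{n-2}} .
\end{equation}
We show that, when the free boundary crosses a suitable interval, the orbit of \eqref{E.recursion} is shifted by one step. On the way, the trajectory must pass through a reflection symmetric one, and this is the shell.

\subsection{Organization of the paper}
Section \ref{S.two} concerns radial solutions of two equations and proves the existence of shells. Section \ref{S.general} establishes the superposition principle for any number of equations and deduces Theorems \ref{T.main}--\ref{T.general}.

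\section{The case $m=2$: radial solutions}\label{S.two}

In this section we consider \eqref{E.general} with $\gamma<2$, $\mu>0$ and $b:=-\beta>0$. Put $\si:=q-1=\frac2{n-2}$. We write radial solutions as
\begin{equation}\label{E.EF}
x\mapsto(\si|x|)^{-1/\si}\,(u(t),v(t)),\qquad t=-\si^{-1}\log|x|,
\end{equation}
so that \eqref{E.general} becomes
\begin{equation}\label{E.ODE}
u''=u-u^p+b\tfrac\alpha q\,u^{\alpha-1}v^\gamma,\qquad v''=v-\mu v^p+b\tfrac\gamma q\,u^\alpha v^{\gamma-1}.
\end{equation}
The bubble $U$ corresponds to
\[
w(t):=q^{\frac1{2\si}}(\cosh\si t)^{-\frac1\si},\qquad w(t)\sim\kappa\e^{-|t|}\ \text{ as }|t|\to\infty,\quad\kappa:=(4q)^{\frac1{2\si}},
\]
and $w(t-D)$ corresponds to $U_{\delta,0}$ with $\delta=\e^{-\si D}$. Set
\[
E(y):=\tfrac12y'^2-\tfrac12y^2+\tfrac1{2q}y^{2q},\qquad W:=\tfrac bq\,u^\alpha v^\gamma .
\]
Then $E(w)=0$. System \eqref{E.ODE} is Hamiltonian, and all the solutions considered below lie on the energy level of $(w,0)$:
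\begin{equation}\label{E.energy}
E(u)+\tfrac12v'^2-\tfrac12v^2+\tfrac\mu{2q}v^{2q}=W .
\end{equation}

\begin{definition}\label{D.shell}
A \emph{shell} with parameters $0<s<D/2$ is a nonnegative solution $(u,v)\in C^2(\RR;\RR^2)$ of \eqref{E.ODE} which is invariant under $t\mapsto D-t$, equals $(w,0)$ on $(-\infty,s]$, and has $v>0$ on $(s,D-s)$. Its \emph{length} is $d:=\si D$ and its \emph{aperture} is $\rho:=2\arctan\e^{-\si s}$.
\end{definition}

\begin{theorem}\label{T.shell}
Let $\rho_0>0$. System \eqref{E.ODE} has a shell of aperture less than $\rho_0$ in each of the following cases:
\begin{itemize}
\item[(a)] $n\ge3$, $\gamma<2$, $b>0$ is arbitrary, and $\mu$ is large enough in terms of $n,\gamma,b,\rho_0$;
\item[(b)] $n\ge5$, $\alpha=\gamma=q$, $\mu=1$, and $b>0$ is small enough in terms of $n,\rho_0$.
\end{itemize}
\end{theorem}

Since \eqref{E.ODE} is reversible, it suffices to find a solution that leaves $(w,0)$ at a large time $s$ and reaches, with $v$ staying positive, a time where $u'=v'=0$. Even reflection at that time then gives a shell.

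\subsection{Leaving the dead core}
Put $\nu:=\frac2{2-\gamma}>2$.

\begin{lemma}\label{L.birth}
For each $s>0$ there is a $C^2$ solution $\mathbf z_s=(u,v)$ of \eqref{E.ODE} on some interval $(-\infty,s+\tau]$, equal to $(w,0)$ for $t\le s$, with $u,v>0$ and $u'<0<v'$ on $(s,s+\tau]$. The number $\tau>0$ can be chosen locally uniformly in $s$, and $(\mathbf z_s,\mathbf z_s')(s+\tau)$ is continuous in $s$.
\end{lemma}

\begin{proof}
Write $u(s+t)=y(t)$ and $v(s+t)=t^\nu\e^{\chi(t)}$. Since $\nu(\gamma-1)=\nu-2$, the system becomes
\begin{align*}
y(t)&=w(s)+tw'(s)+\int_0^t(t-r)\big[y-y^p+b\tfrac\alpha q\,y^{\alpha-1}r^{\nu\gamma}\e^{\gamma\chi}\big](r)\,dr,\\
\chi(t)&=\log\int_0^1(1-r)\,r^{\nu-2}\,\Phi(tr)\,dr,
\end{align*}
where $\Phi(t):=b\frac\gamma q\,y^\alpha\e^{(\gamma-1)\chi}+t^2\e^\chi\big(1-\mu(t^\nu\e^\chi)^{p-1}\big)$. Let $\chi_s$ be the constant that solves the second equation at $t=0$ when $y=w(s)$. Consider the pairs $(y,\chi)\in C([0,\tau])^2$ with $|y-w(s)|\le\eta$ and $|\chi-\chi_s|\le1$.

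The second right-hand side differs from $\chi_s$ by at most $\gamma-1+O(\eta+\tau^2)$. Its Lipschitz constant is $\gamma-1+O(\tau^2)$ in $\chi$, and some $C_1$ in $y$. The first right-hand side differs from $w(s)$ by $O(\tau)$ and has Lipschitz constant $O(\tau^2)$. Recall that $\gamma-1<1$. Choosing first $\eta$ and then $\tau$ small, we obtain a contraction for the norm $\|\chi\|_\infty+2C_1\|y\|_\infty$, locally uniformly in $s$.

The fixed point is continuous in $s$. It satisfies $\chi(0)=\chi_s$, so its germ does not depend on $\eta$ and $\tau$. For small $\tau$ we have $u'<0$ and $v''=t^{\nu-2}\Phi>0$.
\end{proof}

We continue $\mathbf z_s$ as long as both components are positive. There the system is smooth, so $\mathbf z_s$ depends continuously on $s$.

\subsection{Proof of Theorem \ref{T.shell}(a)}
Fix $s_0>0$ with $w(s_0)<1$ and $2\arctan\e^{-\si s_0}<\rho_0$. For $s\ge s_0$, let $(s,T)$ be the maximal interval on which $\mathbf z_s$ satisfies $u'<0<v'$.

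\medbreak\noindent\emph{Step 1. $T$ is finite, and the sets $\{s\ge s_0:u'(T)<0\}$ and $\{s\ge s_0:v'(T)>0\}$ are disjoint and relatively open.}

On $(s,T)$ we have
\begin{equation}\label{E.Edecr}
E(u)'=b\tfrac\alpha q\,u^{\alpha-1}u'v^\gamma<0,\qquad\text{hence}\qquad u^2\ge-2E(u)>0 .
\end{equation}
So $u$ stays away from zero. Since $u<1$, \eqref{E.energy} bounds $v$, $u'$ and $v'$. The function $\theta:=v'/v$ satisfies
\begin{equation}\label{E.theta}
\theta'=1-\mu v^{p-1}+\gamma Wv^{-2}-\theta^2,\qquad\theta^2+\tfrac\mu q\,v^{p-1}\ge1+2Wv^{-2},
\end{equation}
the inequality being \eqref{E.energy} with $E(u)\le0$. Using it with weight $1$, and then with weight $\frac{2+\gamma}4$, we get
\begin{equation}\label{E.riccati}
\theta'\le-\mu\big(1-\tfrac1q\big)v^{p-1}\qquad\text{and}\qquad\theta'\le1-\tfrac{2-\gamma}4\big(\theta^2+2Wv^{-2}\big).
\end{equation}
As $v$ increases, the first inequality gives $T<\infty$, and therefore $u'(T)v'(T)=0$. A zero of $v'$ at $T$ is simple by the same inequality. A zero of $u'$ at $T$ is simple because $u''\ge u-u^p>0$. Openness follows by continuous dependence.

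\medbreak\noindent\emph{Step 2. If $s=s_0$ and $\mu$ is large, then $u'(T)<0$.}

By \eqref{E.energy}, $\mu v^{2q}\le C(1+v^2)$ with $C$ independent of $\mu$. Thus $v\to0$ uniformly on $[s_0,T]$ as $\mu\to\infty$. It follows that $u-w\to0$ in $C^1$ on $[s_0,\min\{T,s_0+1\}]$. On this interval $u'<0$, and $Wv^{-2}\ge cv^{\gamma-2}\to\infty$ uniformly. By \eqref{E.riccati}, $\theta'\le-c(\theta^2+R^2)$ there, with $R\to\infty$. Such a function is positive only on an interval of length at most $\pi/(2cR)$. Hence $T<s_0+1$ and $u'(T)<0$.

\medbreak\noindent\emph{Step 3. If $\mu$ is fixed and $s$ is large, then $v'(T)>0$.}

Suppose that $v'(T)=0$ along a sequence $s\to\infty$. Constants may now depend on $\mu$. By \eqref{E.theta}, $v(T)\ge c$. Put $\eta:=w(s)$ and $\zeta:=\eta^{\alpha/(2-\gamma)}$, so that $\eta^\alpha\zeta^\gamma=\zeta^2$ and $\zeta=o(\eta)$. The function $G:=\e^{s-t}(v+v')$ satisfies
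\[
G(s)=0,\qquad G'\le C\eta^\alpha\e^{-(2-\gamma)(t-s)}G^{\gamma-1}\quad\text{on }(s,T).
\]
Hence $G\le C\zeta$ and $v\le C\zeta\e^{t-s}$. In particular $\e^{s-T}\le C\zeta$.

Fix $a\in(0,1)$ with $(1-a)\alpha<2-\gamma$. For large $s$ we have $u''\ge a^2u$ on $[s,T]$. Since $u'(T)\le0$, this gives $\eta\ge u(T)\cosh a(T-s)$, and so
\begin{equation}\label{E.uT}
u(T)\le C\eta\zeta^a=o(\zeta).
\end{equation}
On $[s,s+1]$, the coupling term in the equation for $u$ is $O(\zeta^2/\eta)=o(\eta)$, so $u/\eta-\e^{s-t}\to0$ in $C^1$. There $v$ is small, so \eqref{E.theta} gives $v'^2\ge2W\ge c\eta^\alpha v^\gamma$, whence $v\ge c\zeta(t-s)^\nu$. By \eqref{E.Edecr},
\[
u(T)^2\ge-2E(u)(s+1)\ge c\eta^\alpha\zeta^\gamma=c\zeta^2,
\]
which contradicts \eqref{E.uT}.

\medbreak
Since $[s_0,\infty)$ is connected, for large $\mu$ some $s>s_0$ belongs to neither set in Step 1. For this $s$ we have $u'(T)=v'(T)=0$. \qed

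\subsection{The transition estimates}
From now until the end of this section, $n\ge5$, $\alpha=\gamma=q$ and $\mu=1$. Thus $\si\le\frac23$, $\nu=\frac2{1-\si}$, the system is symmetric in $u$ and $v$, and
\begin{equation}\label{E.sym}
E(u)+E(v)=\tfrac bq(uv)^q,\qquad E(v)'=b\,u^qv^\si v'.
\end{equation}
Define $\ep\in(0,1)$ and $L,K,\ell$ by
\begin{equation}\label{E.parameters}
b=\frac{2\ep^{1-\si}}{\kappa^qL},\qquad L:=|\log\ep|,\qquad K:=\log L,\qquad\ell:=L^{-\frac1{1-\si}} .
\end{equation}
The shooting parameter will range over $[s_-,s_+]$, where
\begin{equation}\label{E.spm}
\e^{\nu s_-}=K,\qquad\e^{\nu\si s_+}=L/K .
\end{equation}
As $b\to0$, we have $\ep\to0$, $s_-\to\infty$ and $s_-<s_+=O(\log L)$. We always take $b$ small. The constants $c,C$, and those implicit in $\asymp$, depend only on $n$. The symbol $o(1)$ refers to $b\to0$, and is uniform in all the data allowed by the statements.

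We follow trajectories through two kinds of events. In both, the roles of $u$ and $v$ may be exchanged.
\begin{itemize}
\item A \emph{peak} with data $(A,B)$ is a time at which
\[
u'=0,\qquad1\le u\le2w(0),\qquad v=\ep(A+B)>0,\qquad v'=\ep(A-B).
\]
\item A \emph{crossing} with data $(x,\lambda)$ is a time at which
\[
u=v=(\kappa\ep x)^{1/2},\qquad u'<0<v',\qquad E(v)-E(u)=2\ep^2x\lambda .
\]
\end{itemize}
Let $h(y):=(y^2-y^{2q}/q)^{1/2}$ for $0\le y\le w(0)$. Then $2E(y)=y'^2-h(y)^2$ and $|w'|=h(w)$.

\begin{lemma}\label{L.shadow}
Let $y$ be a $C^2$ function on $[t_0,t_1]\subset[-\frac23L,\frac23L]$ with
\[
w/2\le y\le2w,\qquad|E(y)|\le C\ep^2,\qquad|y''-y+y^p|\le Cb .
\]
Assume either that $|t_0|\ge1$, $y(t_0)=w(t_0)$ and $y'(t_0)w'(t_0)>0$, or that $t_0=0$, $y'(0)=0$ and $y(0)=w(0)+O(\ep^2)$. Then $y=(1+o(1))w$, $y'=w'+o(w)$ and $y''=w''+o(1)$ on $[t_0,t_1]$.
\end{lemma}

\begin{proof}
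On $[-1,1]$ we use continuous dependence for the equation $y''=y-y^p$. On each of the regions $t\le-1$ and $t\ge1$, write $y=w\circ\phi$, where $\phi-t=o(1)$ and $\phi'>0$ at the initial time. As long as $|\phi-t|\le\frac12$, we have $h(y)\ge cy\ge c\ep^{2/3}$. Therefore $\phi'^2=1+2E(y)/h(y)^2=1+O(\ep^{2/3})$. So $\phi-t$ changes by $O(L\ep^{2/3})=o(1)$, and the estimates follow.
\end{proof}

\begin{lemma}[Reaching a crossing]\label{L.descent}
\leavevmode
\begin{itemize}
\item[(i)] A peak with $\sqrt K\ell\le A\le2$ and $B\le A$ is followed by a crossing with
\[
x=(1+o(1))A,\qquad\lambda=A^\si-2B+o(A^\si).
\]
\item[(ii)] For $s\in[s_-,s_+]$, the solution $\mathbf z_s$ reaches a crossing with $x\asymp\ell\e^{-\nu s}$ and $\lambda=(1+o(1))x^\si$.
\end{itemize}
In both cases the crossing is the first zero of $u-v$ after the starting time, and $u,v>0$ between the two times.
\end{lemma}

\begin{proof}
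In case (i), put the peak at $t_0=0$ and let $\Gamma:=\ep A$. Note that $|B|\le A$. By \eqref{E.sym}, $E(u)(0)=O(\ep^2)$, which together with $u(0)\ge1$ gives $u(0)=w(0)+O(\ep^2)$. In case (ii), let $t_0:=s$ and $\Gamma:=\ep\ell\e^{-\nu s}$. By \eqref{E.parameters},
\begin{equation}\label{E.Gamma}
\ep L^{-C}\le\Gamma\le2\ep,\qquad b=o(\Gamma^{1-\si})\ \text{ in case (i)},\qquad b\e^{-2s}\asymp\Gamma^{1-\si}\ \text{ in case (ii)}.
\end{equation}

Let $[t_0,t_1]$, with $t_1\le\frac23L$, be the maximal interval on which $w/2\le u\le2w$ and $v\le\ep^{1/4}$. There $v''\ge bu^qv^\si$, so $v$ and $v'$ are positive for $t>t_0$. With $G:=\e^{-t}(v+v')$ we have $v,v'\le\e^tG$ and $G'=\e^{-t}(bu^qv^\si-v^p)$. Hence
\begin{equation}\label{E.G}
-\ep^{\si/2}G\le G'\le Cb\,\e^{-2t}G^\si .
\end{equation}
By \eqref{E.Gamma}, this gives $G\le C\Gamma$. So $v\le C\ep^{1/3}$ and $uv\le C\Gamma$. From \eqref{E.sym} we obtain
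\begin{equation}\label{E.exchange}
0\le E(v)'\le Cb\Gamma^q\le C\ep^2/L,\qquad|E(u)|+|E(v)|\le C\ep^2 .
\end{equation}
Lemma \ref{L.shadow} applies to $u$, and thus $t_1=\frac23L$.

In case (i), \eqref{E.Gamma} and \eqref{E.G} give $G=(2+o(1))\ep A$ on $[0,t_1]$. In case (ii), we have $v''\ge cb\e^{-qs}v^\si$ on $[s,s+1]$, and so $v'^2\ge cb\e^{-qs}v^q$. Integrating,
\[
G(s+1)\ge c\,\e^{-s}(b\e^{-qs})^{\frac1{1-\si}}\ge c\Gamma .
\]
Since $s=O(\log L)$, \eqref{E.G} now shows that $G=(2+o(1))\ep A$ on $[\sqrt L,t_1]$ for some $A\asymp\Gamma/\ep$. In this case we put $B:=0$.

In both cases, integration of $(\e^tv)'=\e^{2t}G$ and Lemma \ref{L.shadow} give, on $[2\sqrt L,t_1]$,
\[
v,\ v'=(1+o(1))\,\ep A\e^t,\qquad u,\ -u'=(1+o(1))\,\kappa\e^{-t}.
\]
Before this interval, $v=o(u)$. So the first zero of $u-v$ is a crossing, at a time $t_c=\frac L2+O(\log L)$, with $x=(1+o(1))A$. On $[2\sqrt L,t_c]$ we have
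\[
E(v)'=(1+o(1))\,b(\kappa\ep A)^q=(2+o(1))\,\ep^2A^q/L .
\]
By \eqref{E.exchange}, the interval $[t_0,2\sqrt L]$ contributes $o(\ep^2A^q)$ to $E(v)$. Also $E(v)(t_0)=-2\ep^2AB+O((\ep A)^{2q})$. Therefore
\[
E(v)(t_c)=\ep^2A\big(A^\si-2B+o(A^\si)\big).
\]
Finally, $E(u)+E(v)=O(\ep^2A^q/L)$ at $t_c$, and $|B|\le CA^\si$. This gives the formula for $\lambda$.
\end{proof}

\begin{lemma}[Reaching a peak]\label{L.ascent}
A crossing with $x^\si\ge\sqrt K\ell$, $x\le2$ and $0\le\lambda\le2x^\si$ is followed by a peak of the increasing component, with
\[
A=\tfrac12(x^\si+\lambda)+o(x^\si),\qquad B=x+o(x^\si).
\]
The peak is the first zero of the derivative of that component, this zero is simple, and $u,v>0$ up to it.
\end{lemma}

\begin{proof}
Let $v$ be the increasing component and $r:=(\kappa\ep x)^{1/2}$. Translate time so that the crossing occurs at the $t_0<0$ with $w(t_0)=r$. Since $x\ge L^{-C}$, we have $t_0=-\frac L2+O(\log L)$ and $\e^{t_0}r=(1+o(1))\ep x$. For a constant $\Lambda$ to be chosen, let $[t_0,t_1]$, with $t_1\le1$, be the maximal interval on which
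\begin{equation}\label{E.boot}
w/2\le v\le2w,\qquad\tfrac12\ep x\e^{-t}\le u\le\ep\big(2x\e^{-t}+\Lambda x^\si\e^t\big).
\end{equation}
On it $u=O(\ep^{1/2})$. So $h(u)=(1+o(1))u$ and $\omega:=h'(u)-1=O(\ep^\si)$. Define $\cA(t)$ and $\cB(t)$ by
\[
h(u)=\ep(\cA\e^t+\cB\e^{-t}),\qquad u'=\ep(\cA\e^t-\cB\e^{-t}).
\]
Then $E(u)=-2\ep^2\cA\cB$. The equation $u''=h(u)h'(u)+bv^qu^\si$ becomes
\begin{equation}\label{E.AB}
\cA'=\omega\cA+F,\qquad\cB'=-\omega\cB-\e^{2t}F,\qquad F:=\frac{\e^{-t}}L\Big(\frac v\kappa\Big)^q\Big(\frac u\ep\Big)^\si .
\end{equation}
At $t_0$, \eqref{E.sym} gives $E(u)=-\ep^2x\big(\lambda-\frac{x^\si}{qL}\big)$. Hence $u'(t_0)=-(1+o(1))r$ and
\[
\cB(t_0)=(1+o(1))x,\qquad\cA(t_0)=\big(\tfrac12+o(1)\big)\Big(\lambda-\frac{x^\si}{qL}\Big).
\]
The lower bound on $x$ implies $x^{\si^2}/L=x^\si(\ell/x^\si)^{1-\si}=o(x^\si)$. Thus, by \eqref{E.boot},
\begin{equation}\label{E.F}
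c\,x^\si/L\le F\le Cx^\si/L+o(x^\si)\,\e^{2\si t},
\end{equation}
with $c,C$ independent of $\Lambda$. Since $\int|\omega|\,dt=o(1)$, integration of \eqref{E.AB} yields
\begin{equation}\label{E.ABbounds}
\big(c(t-t_0)-1\big)\frac{x^\si}L\le\cA\le C_0x^\si,\qquad\cB=(1+o(1))x+o(x^\si)\,\e^{2t},
\end{equation}
with $C_0$ independent of $\Lambda$.

Choose $\Lambda=2C_0$. Then the upper bound for $u$ in \eqref{E.boot} is strict. Next, $(\e^tu)'\ge\e^t(h(u)+u')=2\ep\e^{2t}\cA$, and $\cA\ge0$ for $t\ge t_0+C$. Hence
\[
\e^tu\ge\e^{t_0}r-C\ep\e^{2t_0}=(1+o(1))\ep x,
\]
so the lower bound for $u$ is strict too. Finally, $E(u)=O(\ep^2)$ and $uv=O(\ep)$, so $E(v)=O(\ep^2)$ and Lemma \ref{L.shadow} applies to $v$. We conclude that $t_1=1$, and that $v'$ has exactly one zero in $[t_0,1]$. This zero is simple, and it is a peak at a time $t_*=o(1)$.

On $[t_0,-\sqrt L]$ we have $x^\si\e^{2t}=o(x)$. So $u=(1+o(1))\ep x\e^{-t}$, $v=(1+o(1))\kappa\e^t$ and $F=(1+o(1))x^\si/L$ there. By \eqref{E.F}, the integral of $F$ over $[-\sqrt L,t_*]$ is $o(x^\si)$. Therefore $\cA(t_*)=\frac12(\lambda+x^\si)+o(x^\si)$, while $\cB(t_*)=x+o(x^\si)$ by \eqref{E.ABbounds}. The data $(A,B)$ differ from $(\cA(t_*),\cB(t_*))$ by $o(x^\si)$.
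\end{proof}

\subsection{The reduced problem}
Let $s\in[s_-,s_+]$. Denote by $(x_0,\lambda_0)$ the data of the first crossing of $\mathbf z_s$, by $(A_1,B_1)$ those of the next peak, by $(x_1,\lambda_1)$ those of the next crossing, and so on. To these events we attach the numbers
\[
I_{2j}:=\lambda_j,\qquad I_{2j-1}:=A_j-B_j .
\]
We follow the sequence of events up to and including the first one with $I_k\le0$.

Let us check that Lemmas \ref{L.descent} and \ref{L.ascent} apply at each step. By Lemma \ref{L.descent}(ii) and \eqref{E.spm}, we have $I_0>0$, $x_0=o(1)$ and $x_0^\si\ge cK\ell$. Suppose that $x_0\le x_j\le2$ and $0<\lambda_j\le\frac54x_j^\si$, as is the case for $j=0$. Then Lemma \ref{L.ascent} applies, and
\[
\big(\tfrac12+o(1)\big)x_j^\si\le A_{j+1}\le\big(\tfrac98+o(1)\big)x_j^\si .
\]
Since $\frac98\,2^\si<2$, we get $\sqrt K\ell\le A_{j+1}\le2$. If $I_{2j+1}>0$, Lemma \ref{L.descent} applies in turn. It gives $x_0\le x_{j+1}\le2$ and $\lambda_{j+1}\le(1+o(1))x_{j+1}^\si$, which closes the induction.

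Put $x_{-1}:=0$. Whenever the left-hand sides are defined, the two lemmas give, uniformly in $j$ and $s$,
\begin{equation}\label{E.reduced}
\begin{aligned}
I_{2j}&=x_j^\si-2x_{j-1}+o(x_j^\si),\\
I_{2j+1}&=x_j^\si-x_{j-1}-x_j+o(x_j^\si),\\
x_{j+1}&=x_j^\si-x_{j-1}+o(x_j^\si),
\end{aligned}
\end{equation}
and
\begin{equation}\label{E.rough}
I_{2j+1}\ge\tfrac13x_j^\si-x_j,\qquad\tfrac13x_j^\si\le x_{j+1}\le2x_j^\si .
\end{equation}
Define $\bar x$ by $\bar x^{1-\si}=\frac1{20}$. From \eqref{E.reduced}, \eqref{E.rough} and $x_{j+1}\le2x_{j+1}^\si$ we see that
\begin{equation}\label{E.tail}
I_0,\dots,I_{2j}>0\ \text{ and }\ x_j\le\bar x\qquad\Longrightarrow\qquad I_{2j+1},\,I_{2j+2}>0\ \text{ and }\ x_{j+1}\ge6x_j .
\end{equation}

The key point is that the two ends of $[s_-,s_+]$ produce asymptotically the same sequence, shifted by one step. Put
\[
y_j:=x_j(s_-),\qquad z_j:=x_{j+1}(s_+).
\]
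By \eqref{E.tail}, both sequences are defined and increasing up to the first index $J$ with $\max\{y_J,z_J\}>\bar x$.

\begin{lemma}\label{L.shift}
As $b\to0$, we have $y_{J-1}/z_{J-1}\to1$ and $y_J/z_J\to1$.
\end{lemma}

\begin{proof}
By Lemma \ref{L.descent}(ii), \eqref{E.spm}, \eqref{E.rough} and the identity $\ell^\si=L\ell$, we have $y_0\asymp\ell/K$ and $z_0\asymp K\ell$. In particular $-\log y_0\ge cK$ and $-\log z_0\ge cK$. Iterating \eqref{E.rough}, we find $\si^JK\le C$, that is, $J\ge c\log K$.

Let $R_j:=|\log(y_j/z_j)|$, so that $R_0,R_1\le C\log K$. For $1\le j<J$, \eqref{E.reduced} gives
\[
\log y_{j+1}=\si\log y_j+\log\big(1-y_{j-1}y_j^{-\si}\big)+o(1),\qquad0<y_{j-1}y_j^{-\si}\le\tfrac1{20},
\]
and the same holds for $z_j$. On $(0,\frac1{20}]$, the function $\log(1-r)$ is $\frac1{19}$-Lipschitz with respect to $\log r$. Since $\si\le\frac23$,
\[
R_{j+1}\le\si R_j+\tfrac1{19}(R_{j-1}+\si R_j)+o(1)\le\tfrac45\max\{R_j,R_{j-1}\}+o(1).
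\]
Hence $R_j\le C(\frac45)^{j/2}\log K+o(1)$ for $j\le J$. For $j=J-1$ and $j=J$, this is at most $CK^{-c}\log K+o(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{T.shell}(b)}
We claim that, for every small $b$, there are $s\in[s_-,s_+]$ and $k\ge1$ with $I_k(s)=0$.

Suppose that this fails along a sequence $b\to0$. Each event is the first zero, after the previous event, of $u-v$, $u'$ or $v'$, and this zero is simple. So each $I_k$ is continuous in $s$ where it is defined. By connectedness and induction on $k$, there is $N\in\mathbb N\cup\{\infty\}$, \emph{independent of $s$}, such that $I_k>0$ for $k<N$, and $I_N<0$ if $N$ is finite. By \eqref{E.tail} at $s=s_+$, we have $N\ge2J+3$.

Pass to a subsequence along which $N-2J\to M\in\{3,4,\dots\}\cup\{\infty\}$ and, using Lemma \ref{L.shift},
\[
y_{J-1},\,z_{J-1}\to X_{-1},\qquad y_J,\,z_J\to X_0 .
\]
Here $X_0\ge\bar x$ and $X_0\ge6X_{-1}$. For $0\le2i\le M$, define
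\[
X_{i+1}:=X_i^\si-X_{i-1}.
\]
This makes sense because, by \eqref{E.reduced}, \eqref{E.rough} and induction, $X_i=\lim y_{J+i}\in(0,2]$ for these $i$. The increments $a_i:=X_i-X_{i-1}$ satisfy
\begin{equation}\label{E.increments}
a_0>0,\qquad a_{i+1}-a_i=X_i^\si-2X_i .
\end{equation}
Put $\iota_{2i-1}:=a_i$ and $\iota_{2i}:=a_i+a_{i+1}$. By \eqref{E.reduced}, for fixed $k$,
\begin{equation}\label{E.limits}
I_{2J+k}(s_-)\to\iota_k\quad(0\le k\le M),\qquad I_{2J+2+k}(s_+)\to\iota_k\quad(0\le k\le M-2).
\end{equation}
In particular $\iota_k\ge0$ for $0\le k<M$. Let $X_*>0$ be the solution of $X_*^\si=2X_*$.

If $M=\infty$, the sequence $X_i$ is nondecreasing and bounded, so it increases to $X_*$. Then \eqref{E.increments} gives $a_i\ge a_0>0$ for all $i$, which is absurd.

If $M$ is finite, then $I_N(s_+)<0$ and \eqref{E.limits} give $\iota_{M-2}\le0$. Thus
\[
\iota_{M-2}=0,\qquad\iota_{M-3}\ge0,\qquad\iota_{M-1}\ge0 .
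\]
If $M-2=2i$, this says that $a_i=a_{i+1}=0$. If $M-2=2i-1$, it says that $a_i=0$ and $a_{i-1},a_{i+1}\ge0$. Then $X_{i-1}=X_i$, so \eqref{E.increments} gives $a_{i+1}=-a_{i-1}$, and again $a_i=a_{i+1}=0$. In both cases $X_{i-1}=X_i=X_*$. Solving the recursion backwards, we find $a_0=0$. This contradiction proves the claim.

Let $t_*$ be the time of the event with $I_k(s)=0$. If it is a peak, then $u'(t_*)=v'(t_*)=0$, and we obtain a shell with $D=2t_*$. If it is a crossing, then $u=v$ and $u'=-v'$ at $t_*$. We continue the solution by $(u,v)(t):=(v,u)(2t_*-t)$ for $t\ge t_*$. It has $v>0$ on $(s,2t_*]$, and it equals $(0,w(t-2t_*))$ near $2t_*$. So $u'=v'=0$ at $2t_*$, and we obtain a shell with $D=4t_*$. In both cases the aperture tends to zero with $b$, because $s\ge s_-\to\infty$. \qed

\begin{remark}\label{R.limit}
Some restriction on the coefficients is needed for shells to exist: there are none if $\alpha=\gamma=q<2$, $\mu=1$ and $b>1$. Indeed, at a positive maximum of $uv$ we have $v'/v=-u'/u=:\theta$. With $\Psi:=(uv)^{q-2}(u^2+v^2)$,
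\[
(\log uv)''=2(1-\theta^2)-u^{2\si}-v^{2\si}+b\Psi .
\]
Now $\Psi-u^{2\si}-v^{2\si}=(v^q-u^q)(u^{q-2}-v^{q-2})\ge0$, and \eqref{E.sym} gives $2(1-\theta^2)\ge-\frac{b-1}q\Psi$. Hence $(\log uv)''>0$, a contradiction.
\end{remark}

\section{The case $m\ge2$: superposition}\label{S.general}

Choose $\beta_\star$ and $\mu_\star$ according to Theorem \ref{T.shell}, with $\alpha=\gamma=q$ and $\rho_0=\pi/8$. Under the assumptions of Theorem \ref{T.main}, for each $j\ge2$ the two equations for $(u_1,u_j)$, with the other components set to zero, have a shell. We fix one, and call its length $d_j$ and its aperture $\rho_j$. In this section a solution is allowed to have trivial components.

\subsection{Shells attached to edges}
Let $PQ$ be an edge of colour $j$. We denote by $\cC(P,Q)\subset\Sn$ the set of endpoints of the geodesic rays from $P$ that form an angle at most $\rho_j$ with the edge. Seen from $P$, it is a closed cap of radius $\rho_j$. The angle condition for admissible trees says precisely that the caps at each vertex are pairwise disjoint. Put $\Sigma_{PQ}:=\cC(P,Q)\cap\cC(Q,P)$.

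For the model edge, with $P=(1,0)$ and $Q=(\e^{-d_j},0)$, let $\bS_{PQ}$ be the function whose components $1$ and $j$ are given by the shell through \eqref{E.EF}, the others being zero. A ray from $(1,0)$ at an angle $\vartheta$ from the downward vertical ends on the sphere $|x|=\tan(\vartheta/2)$. Hence
\[
\cC(P,Q)=\{|x|\le\e^{-\si s}\},\qquad\cC(Q,P)=\{|x|\ge\e^{-d_j+\si s}\}\cup\{\infty\},
\]
which correspond to $t\ge s$ and to $t\le D-s$. By Definition \ref{D.shell},
\begin{equation}\label{E.caps}
\cC(P,Q)\cup\cC(Q,P)=\Sn,\qquad\bS_{PQ}=\bU_P\ \text{ outside }\cC(P,Q),\qquad\bS_{PQ}=\bU_Q\ \text{ outside }\cC(Q,P).
\end{equation}
Moreover, the $j$-th component of $\bS_{PQ}$ is positive exactly in the interior of $\Sigma_{PQ}$. Since $\bS_{PQ}$ is a bubble near $0$ and near $\infty$, the quotient $\bS_{PQ}/U$ is $C^2$ on $\Sn$. So $\bS_{PQ}$ and all its conformal images are classical solutions of finite energy.

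The conformal maps that preserve the annulus $\Sigma_{PQ}$ form the group generated by $O(n)$ and the inversion $x\mapsto\e^{-d_j}x/|x|^2$. This group is also the stabilizer of the unoriented model edge, and it fixes $\bS_{PQ}$. Therefore $\bS_{gP\,gQ}:=g\cdot\bS_{PQ}$ defines a solution for every unoriented edge of colour $j$. The properties above hold for all such edges, and the set $\Sigma_{PQ}$ and the colour determine the edge. Since the conformal group acts continuously on $\dot H^1(\RR^n)$, the solution depends continuously on the edge.

Put $\mathcal E_j:=\|\bS_{PQ}\|^2-\|U\|^2$. The first component of $\bS_{PQ}$ satisfies $\|u_1\|^2\le\int u_1^{2q}$, so $\|u_1\|\ge\|U\|$ by the sharp Sobolev inequality. Thus $\mathcal E_j>0$.

\subsection{The superposition principle}
For an admissible tree $\cT$, define
\begin{equation}\label{E.formula}
\bu_\cT:=\sum_{\text{edges }PQ}\bS_{PQ}-\sum_{\text{vertices }P}(\deg P-1)\,\bU_P .
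\end{equation}
For each vertex $P$, let $\Omega_P:=\Sn\setminus\bigcup_Q\cC(P,Q)$, where $Q$ runs over the neighbours of $P$. This set is open. It is nonempty because $\Sn$ is connected and the caps are disjoint.

\begin{proposition}\label{P.glue}
The sets $\Omega_P$ and $\Sigma_{PQ}$ form a partition of $\Sn$, and
\[
\bu_\cT=\bU_P\ \text{ in }\Omega_P,\qquad\bu_\cT=\bS_{PQ}\ \text{ in }\Sigma_{PQ}.
\]
The function $\bu_\cT$ is a nonnegative classical solution. If $\cT$ has $k_j$ edges of colour $j$, then $\|\bu_\cT\|^2=\|U\|^2+\sum_jk_j\mathcal E_j$.
\end{proposition}

\begin{proof}
We use induction on the number of edges. If $\cT$ is a single vertex $P$, then $\bu_\cT=\bU_P$. Otherwise, $\cT$ is obtained from an admissible tree $\cT'$ by attaching a leaf $Q$ to a vertex $P$, and
\[
\bu_\cT=\bu_{\cT'}+\bS_{PQ}-\bU_P .
\]
Let $\Omega_P'$ be the set associated with $P$ in $\cT'$. By admissibility, $\cC(P,Q)\subset\Omega'_P$. So the open sets $\Omega'_P$ and $\Sn\setminus\cC(P,Q)$ cover $\Sn$. By the induction hypothesis and \eqref{E.caps},
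\begin{align*}
\bu_{\cT'}=\bU_P\quad&\text{and}\quad\bu_\cT=\bS_{PQ}&&\text{in }\Omega'_P,\\
\bS_{PQ}=\bU_P\quad&\text{and}\quad\bu_\cT=\bu_{\cT'}&&\text{in }\Sn\setminus\cC(P,Q).
\end{align*}
Hence $\bu_\cT$ agrees with a nonnegative solution near every point. The same identities give
\[
|\nabla\bu_\cT|^2+|\nabla\bU_P|^2=|\nabla\bu_{\cT'}|^2+|\nabla\bS_{PQ}|^2\quad\text{in }\RR^n,
\]
which proves the energy formula. Finally, $\Omega'_P$ is the disjoint union of $\Omega_P$ and $\cC(P,Q)$. By \eqref{E.caps}, $\cC(P,Q)$ is the disjoint union of $\Sigma_{PQ}$ and $\Omega_Q$.
\end{proof}

The components $u_2,\dots,u_m$ of $\bu_\cT$ have disjoint supports. This is why the couplings between them play no role.

We shall also use the fact that caps are nested along a path $P_0,P_1,\dots,P_k$ in $\cT$. By admissibility and \eqref{E.caps},
\begin{equation}\label{E.nested}
\cC(P_i,P_{i+1})\subset\Sn\setminus\cC(P_i,P_{i-1})\subset\cC(P_{i-1},P_i).
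\end{equation}
Consequently $\cC(P_0,P_1)\cup\cC(P_k,P_{k-1})=\Sn$. Two caps of radius less than $\pi/8$, seen from the same point, cannot cover $\Sn$. So distinct vertices of $\cT$ are distinct points of $\HH$.

\subsection{Proof of Theorem \ref{T.main}}
(i) If every colour occurs in $\cT$, no component of $\bu_\cT$ is trivial. Continuity and equivariance are clear from \eqref{E.formula}. In view of Proposition \ref{P.glue}, only injectivity remains. The connected components of $\{u_j>0\}$ are the interiors of the sets $\Sigma_{PQ}\cap\RR^n$, with $PQ$ an edge of colour $j$. Each of these sets determines its edge, so $\bu_\cT$ determines $\cT$.

\smallbreak
(ii) Fix totally geodesic subspaces $\{P_0\}=\HH^0\subset\HH^1\subset\dots\subset\HH^{n+1}=\HH$, and for each $i\ge1$ a connected component $\HH^i_+$ of $\HH^i\setminus\HH^{i-1}$. Fix also a sequence of $k$ colours in which every colour occurs. Let $\mathcal M$ be the set of paths $P_0,P_1,\dots,P_k$, with these colours and the corresponding edge lengths, such that
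\begin{itemize}
\item $P_i\in\HH^i_+$ for $1\le i\le n+1$;
\item the angles at $P_1,\dots,P_{k-1}$ are larger than $\pi/2$;
\item the angle at $P_1$ is smaller than the angle at $P_{k-1}$.
\end{itemize}
These paths are admissible trees. Any prescribed angles in $(\pi/2,\pi)$ are compatible with the first condition, so $\mathcal M$ is nonempty. The direction of the $i$-th edge varies in a sphere of dimension $\min\{i-1,n\}$, subject only to open conditions. Hence $\mathcal M$ is a manifold of dimension
\[
\sum_{i=1}^k\min\{i-1,n\}=kn-\tfrac12n(n+1).
\]
By (i), the solutions $\bu_\cT$ with $\cT\in\mathcal M$ form a continuous family of constant energy.

Suppose that $g\cdot\bu_\cT=\bu_{\cT'}$ with $\cT,\cT'\in\mathcal M$. Then $g\cT=\cT'$ by (i). By the third condition, $g$ preserves the order of the vertices. So it fixes $P_0$. It also preserves each $\HH^i$, which is spanned by $P_0,\dots,P_i$, and each $\HH^i_+$. Thus $g$ is the identity and $\cT=\cT'$. \qed

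\subsection{Proof of Theorem \ref{T.blowup}}
By Theorem \ref{T.shell}(b), we can choose the shells so that their apertures tend to zero as $\beta\to0^-$. For each $l\in\mathbb N$, take pairwise disjoint finite sets $F^l_2,\dots,F^l_m\subset\RR^n$, with $F_j^l$ at Hausdorff distance less than $1/l$ from $Z_j$. Consider the star with centre $(1,0)$ that has one edge of colour $j$ pointing to each point of $F^l_j$. For fixed $l$ and small $|\beta|$, the caps at the centre are disjoint and have Euclidean diameter less than $1/l$. Let $l=l(\beta)\to\infty$ slowly enough for this to remain true, and let $\bu_\beta$ be the solution given by the star.

Assertion (ii) follows from Proposition \ref{P.glue}. On a cap of colour $j$, the function $u_{j,\beta}$ is the $j$-th component $v$ of a shell, and the support of $v$ lies in that cap. Since $\|v\|^2\le\int v^{2q}$, the Sobolev inequality gives $\int v^{2q}\ge\|U\|^2$. An open ball that meets $Z_j$ contains such a cap for all small $|\beta|$, and the volume of the cap tends to zero. This proves (i). \qed

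\subsection{Proof of Theorem \ref{T.growth}}
Take a vertical path $P_l=(\delta_l,0)$, $l\ge0$, with $\delta_l$ increasing to infinity, whose edges have the prescribed lengths and use all colours. At each $P_l$, attach a straight path of $k_l$ edges of colour $2$ that starts in the horizontal direction $e_1$. This branch ends at
\[
Q_l=\Big(\frac{\delta_l}{\cosh(k_ld_2)},\,x_l\Big),\qquad x_l:=\delta_l\tanh(k_ld_2)\,e_1 .
\]
Choose $k_l$ so large that $|x_l|\ge\delta_l/2$ and $U_{Q_l}(x_l)\ge\max_{[\delta_l/2,\delta_l]}\varphi$.

Let $\cT_l$ consist of the path $P_0,\dots,P_l$ and its branches. All angles equal $\pi/2$ or $\pi$, so $\cT_l$ is admissible. By \eqref{E.nested} and the proof of Proposition \ref{P.glue}, for $l'>l$ we have $\bu_{\cT_{l'}}=\bu_{\cT_l}$ outside $\cC(P_l,P_{l+1})$, and in particular on $\{|x|\le\delta_l\}$. So the sequence $\bu_{\cT_l}$ is eventually constant on every ball. Its limit $\bu$ is a classical solution of \eqref{E.system}.

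Seen from $Q_l$, the point $x_l$ lies straight down, at an angle of at least $\pi/2$ from the only edge at $Q_l$. Hence $u_1(x_l)=U_{Q_l}(x_l)\ge\varphi(|x_l|)$. Seen from $P_l$, the point $-x_l$ lies at an angle of at least $2\arctan\frac12>\pi/8$ from every edge at $P_l$. Hence $u_1(-x_l)=U_{\delta_l,0}(-x_l)\le C|x_l|^{-(n-2)/2}$. \qed

\subsection{Proof of Theorem \ref{T.general}}
Theorem \ref{T.shell}(a) gives a shell of aperture less than $\pi/8$ for \eqref{E.general}. Besides the existence of such shells, the proofs of Theorems \ref{T.main} and \ref{T.growth} used only that the system is local, competitive and conformally invariant. System \eqref{E.general} has these properties, because $\beta<0$ and its right-hand side is homogeneous of degree $p$. \qed

\begin{thebibliography}{99}

\bibitem{CGS} L.~Caffarelli, B.~Gidas and J.~Spruck. Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth. \emph{Comm. Pure Appl. Math.} 42 (1989), 271--297.

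\bibitem{CMP} I.~Ceresa Dussel, M.~Medina and A.~Pistoia. Weakly competing bubbles for a critical elliptic system in higher dimensions. arXiv:2611.27737.

\bibitem{ChMP} H.~Chen, M.~Medina and A.~Pistoia. Segregated solutions for a critical elliptic system with a small interspecies repulsive force. \emph{J. Funct. Anal.} 284 (2023), 109882.

\bibitem{CP} M.~Clapp and A.~Pistoia. Existence and phase separation of entire solutions to a pure critical competitive elliptic system. \emph{Calc. Var. Partial Differential Equations} 57 (2018), Paper No.~23.

\bibitem{CSS} M.~Clapp, A.~Salda\~na and A.~Szulkin. Phase separation, optimal partitions, and nodal solutions to the Yamabe equation on the sphere. \emph{Int. Math. Res. Not.} (2021), 3633--3652.

\bibitem{CEF} C.~Cort\'azar, M.~Elgueta and P.~Felmer. On a semilinear elliptic problem in $\RR^N$ with a non-Lipschitzian nonlinearity. \emph{Adv. Differential Equations} 1 (1996), 199--218.

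\bibitem{dPMPP} M.~del Pino, M.~Musso, F.~Pacard and A.~Pistoia. Large energy entire solutions for the Yamabe equation. \emph{J. Differential Equations} 251 (2011), 2568--2597.

\bibitem{D} W.~Ding. On a conformally invariant elliptic equation on $\RR^n$. \emph{Comm. Math. Phys.} 107 (1986), 331--335.

\bibitem{DKM} T.~Duyckaerts, C.~Kenig and F.~Merle. Solutions of the focusing nonradial critical wave equation with the compactness property. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 15 (2016), 731--808.

\bibitem{ES} A.~Einstein and E.~G.~Straus. The influence of the expansion of space on the gravitation fields surrounding the individual stars. \emph{Rev. Modern Phys.} 17 (1945), 120--124.

\bibitem{FMP} A.~J.~Fern\'andez, M.~Medina and A.~Pistoia. Blowing-up solutions to competitive critical systems in dimension 3. arXiv:2411.07951.

\bibitem{GGZ} Z.~Gao, Q.~Guo and C.~Zhang. Nonradial entire solutions with dead cores for a critical competitive elliptic system in $\RR^N$. arXiv:2612.38172.

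\bibitem{GGT} F.~Gladiali, M.~Grossi and C.~Troestler. Entire radial and nonradial solutions for systems with critical growth. arXiv:1612.03510.

\bibitem{GZ} Q.~Guo and C.~Zhang. Segregated bubbling solutions for a critical Schr\"odinger system of Brezis--Nirenberg type with sublinear competitive coupling. arXiv:2607.26488.

\bibitem{GLW} Y.~Guo, B.~Li and J.~Wei. Entire nonradial solutions for non-cooperative coupled elliptic system with critical exponents in $\RR^3$. \emph{J. Differential Equations} 256 (2014), 3463--3495.

\bibitem{GL} Y.~Guo and J.~Liu. Liouville type theorems for positive solutions of elliptic system in $\RR^N$. \emph{Comm. Partial Differential Equations} 33 (2008), 263--284.

\bibitem{MW} M.~Musso and J.~Wei. Nondegeneracy of nodal solutions to the critical Yamabe problem. \emph{Comm. Math. Phys.} 340 (2015), 1049--1107.

\bibitem{PST} A.~Pistoia, N.~Soave and H.~Tavares. A fountain of positive bubbles on a Coron's problem for a competitive weakly coupled gradient system. arXiv:1812.04280.

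\bibitem{TVY} H.~Tavares, G.~Verzini and J.~Yu. On the emergence of dead cores in elliptic systems with sublinear competitive interactions. arXiv:2607.25943.

\end{thebibliography}

\end{document}
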